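# Frequency Moments Without the Logarithm

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $p>2$ we determine, up to a constant factor, the space needed to $(1\pm\varepsilon)$-approximate $F_p$ in one pass over an insertion-only stream. For streams of polynomial length and $\varepsilon\ge n^{-1/p}$ it is $\Theta(\varepsilon^{-2}n^{1-2/p})$ bits. The number of state changes of the same algorithm is optimal up to a factor $O(\log^*n)$. For $0<p<2$ we use $O(\varepsilon^{-2})+\tilde O(\log n)$ bits, against the known lower bound $\Omega(\varepsilon^{-2}+\log n)$ for $p\ne1$. Thus the multiplicative logarithm that Braverman and Zamir proved necessary for $F_2$ is needed for no other moment.

## 1. Introduction

A stream is a sequence of at most $m$ items from $[n]$, fixed in advance. Let $f_i$ be the number of occurrences of $i$, and let $F_p=\sum_i f_i^p$. An algorithm knows $n,m,\varepsilon$, but not the actual length. It reads the stream once and must output $(1\pm\varepsilon)F_p$ with probability $2/3$.

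The space complexity of this problem has been studied since Alon, Matias and Szegedy [AMS]. Tight bounds are known for $p=0$ [KNW1], for $p=1$ [NY], and for $p=2$, where the answer is $\Theta(\varepsilon^{-2}\log n)$ unless $\varepsilon$ is very small [BZ]. For $p>2$, Indyk and Woodruff [IW] achieved the right power of $n$. The table lists the best other bounds we know of, in bits, for $m=\mathrm{poly}(n)$.

| Range | Previous upper bound | Lower bound |
|---|---|---|
| $0<p<2$, $p\neq1$ | $O(\varepsilon^{-2}\log n)$ [KNW2] | $\Omega(\varepsilon^{-2}+\log n)$ for $\varepsilon\gtrsim n^{-1/2}$ [AMS, Woo] |
| $0<p<1$ | $O(\varepsilon^{-2}\log\frac{\log n}{\varepsilon}+\log\frac1\varepsilon\log n)$ [JW] | the same |
| $p>2$ | $O(n^{1-2/p}(\varepsilon^{-2}\log n+\varepsilon^{-4/p}\log^2n))$ [Gan] | $\Omega(\varepsilon^{-2}n^{1-2/p})$ for $\varepsilon\gtrsim n^{-1/p}$ [CKS, WZ] |
| $p>3$ | $O(\varepsilon^{-20}n^{1-2/p})$ [BKSV] | the same |

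When deletions are allowed, a logarithmic factor is unavoidable [KNW2, LW].

Jayaram, Woodruff and Zhou [JWZ] proposed also counting *state changes*, the updates at which the memory is modified. For $p>2$ they obtained $\tilde O_\varepsilon(n^{1-1/p})$ changes with $\tilde O(\varepsilon^{-4-4p}n^{1-2/p})$ space. They also proved that $\Omega(n^{1-1/p})$ changes are necessary.

We prove the following, for $0<\varepsilon\le1/2$ and sufficiently large $n$.

**Theorem 1.** Fix $p>2$. For $m\ge C_p\,n/\varepsilon$, the space complexity of $F_p$ estimation is
$$\Theta\big(n\log(1+\varepsilon^{-2}n^{-2/p})+\log\log m\big)\ \text{ bits}.$$
The first term is $\Theta(\varepsilon^{-2}n^{1-2/p})$ when $\varepsilon\ge n^{-1/p}$.

**Theorem 2.** Fix $p\in(0,2)\setminus\{1\}$ and let $m=\mathrm{poly}(n)$. Then $F_p$ can be estimated with
$$O\big(\varepsilon^{-2}+\log n\,(\log\log n)^5\big)\ \text{ bits}.$$
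This is optimal up to a constant factor for $n^{-1/2}\le\varepsilon\le(\log n)^{-0.51}$.

**Theorem 3.** Let $p>2$, $\varepsilon\ge n^{-1/p}$ and $m\ge n^2$. The algorithm of Theorem 1 makes $O(\varepsilon^{-1}n^{1-1/p}\log m\,\log^*n)$ state changes. Every algorithm, whatever its space, makes $\Omega(\varepsilon^{-1}n^{1-1/p}\log m)$ changes in expectation on some stream.

For $2<p\le3$, Theorem 1 is new even for constant $\varepsilon$. The range $1<p<2$ was left open in [JW]. An early version of [BZ] claimed that its lower bound extends to that range. The claim was withdrawn, and Theorem 2 shows that it is false.

Two small gaps remain: the $\log\log n$ factors on the additive term in Theorem 2, and the $\log^*n$ factor in Theorem 3. We use no random oracle, and we do not optimize update time.

**Ideas and credit.** Like [JWZ], we sample occurrences and hold them to see whether the item recurs, following Estan and Varghese [EV]. The difficulty is to pay $O(1)$ bits per held sample instead of $\log n$.

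- For $p>2$ we use hashed sampling and growing fingerprints, as in [BKSV]. We replace their tournaments by a cascade of buffers with random promotion, which works for every $p>2$.
- For $p<2$ the fingerprints must instead *shrink* as a sample survives. We achieve this by matching samples against the outputs of other samplers, which contain few distinct items.

The optimal dependence on $\varepsilon$ comes from a mean-square analysis of the recursive sketch of Braverman and Ostrovsky [BO]. A related multilevel idea gives an $O(\varepsilon^{-2}n^{1-2/p}\log^2n\log^2\frac1\varepsilon)$-bit sketch in [WXZ]. Section 5 also uses the random scaling of [AKO].

## 2. Conventions and two tools

Logarithms are base 2. Implicit constants depend on $p$ and on the degree in $\mathrm{poly}(n)$. Outside Sections 4.4 and 6, $n$ is a power of two, and stream lengths and $1/\varepsilon$ are at most $\mathrm{poly}(n)$. Algorithms toss fresh coins and pay for every hash seed they store. Coin biases can be rounded to $O(\log n)$ bits with negligible effect.

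**Buffers.** A multiset of at most $k$ elements of $[U]$ takes $O(k\log(2+U/k))$ bits, by writing its sorted gaps in an Elias code. It can be updated by scanning.

A *buffer of capacity $k$* cuts its incoming entries into consecutive batches of $k$ and keeps only the last two batches. Older entries are *evicted*. The buffer stores a multiset of at most $2k$ entries, each with a batch bit, and one counter. An entry is evicted only after at least $k$ later entries have arrived.

**Halving.** Let $S_0=\mathbb F_2^d$. For $\ell<d$, let $S_{\ell+1}$ be a uniformly random affine hyperplane of $S_\ell$, and put $S_{d+1}=\emptyset$. These sets take $O(d^2)$ bits to store. Write $\chi_\ell(c)=1-2\cdot\mathbf 1[c\in S_{\ell+1}]$.

**Lemma 4.** Let $(a_c)_{c\in S_0}$ be numbers, and let $(\hat a_{\ell,c})_{c\in S_\ell}$ be estimates of them. Suppose that, given $S_\ell$, the set $S_{\ell+1}$ is independent of $(a,\hat a_\ell)$. Then $\hat A=\sum_\ell2^\ell\sum_{c\in S_\ell}\chi_\ell(c)\hat a_{\ell,c}$ satisfies
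$$\mathbb E\Big|\hat A-\sum_ca_c\Big|\le\sqrt2\sum_{\ell=0}^d2^\ell\,\mathbb E\Big(\sum_{c\in S_\ell}(\hat a_{\ell,c}-a_c)^2\Big)^{1/2}.$$

*Proof.* With exact values, $\hat A$ telescopes to $\sum_ca_c$. If $N=|S_\ell|\ge2$, then $\mathbb E\chi_\ell(c)\chi_\ell(c')=-1/(N-1)$ for distinct $c,c'\in S_\ell$. Hence $\mathbb E(\sum_c\chi_\ell(c)x_c)^2\le2\sum_cx_c^2$ for any fixed $x$. This also holds for $N=1$. Apply it to the errors at each level. ∎

## 3. A filter with $O(1)$ bits per sample

In Sections 3 and 4, $p>2$. Fix a rational $r$ with $2<r<\min(p,3)$, and let $\gamma=r-2$.

**Lemma 5.** There is a constant $s_0$ such that, for every power of two $s\ge s_0$ and every $s^r\le V\le\mathrm{poly}(n)$, an algorithm $\mathrm{Filter}(s,V)$ *flags* updates as they arrive, with these guarantees.

(a) On every stream it uses $O(V/s^2)+\mathrm{polylog}\,n$ bits, makes $O((V/s)\log^*s)$ state changes, and flags $O(Vs^{-r}\log^*s)$ updates.

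(b) Suppose the frequency vector $y$ has $\|y\|_r^r\le V$, and $y_i\ge s$. Then with probability at least $1/20$, one of the first $s$ occurrences of $i$ is flagged.

### 3.1 Construction

Choose constants in this order: an integer $b_1$ large, $\eta>0$ small, and $s_0$ large. Let $K$ be the least power of two with $V\le\eta Ks^2$, so $K\ge s^\gamma$. Let $J=\log s-4$.

Each update advances a clock with probability $1/s$. An *epoch* ends after $K$ advances.

Define *types* $b_1<b_2<\dots$, ending at $\log s$, by
$$b_{l+1}=\min(\log s,\lfloor2^{\gamma b_l/16}\rfloor).$$
There are $O(\log^*s)$ types. Each type $b$ has an independent *pipeline*, intended for items with up to $2^b$ occurrences per epoch. The pipeline has two parts.

- A pairwise independent hash function declares each pair (epoch, item) *eligible* with probability $2^b/s$.
- There are *stages* $j=0,\dots,J-1$. Stage $j$ has a buffer of capacity $K_j=\lceil K/(b+j)^4\rceil$. It also has its own pairwise independent fingerprint function $h_j$, with range of size $M_j=2^{b+4j+8}K$.

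The buffers hold *tokens*, which are pairs (birth epoch, fingerprint). On an update $x$ in epoch $e$, the pipeline does the following.

1. Each token $(e',z)$ in stage $j$ with $(e',x)$ eligible and $z=h_j(x)$ is *promoted* with probability $2^{-j}$. All promoted tokens are first removed. Each then enters the next stage as $(e',h_{j+1}(x))$, in order of $e'$. A token entering "stage $J$" disappears and flags the update.
2. If $(e,x)$ is eligible, then with probability $2^{-b}$ a token $(e,h_0(x))$ is *born* into stage 0.

A token in stage $j$ *expires* when its age $e-e'$ reaches $4^j$.

**Space.** We store ages rather than birth epochs. A token of stage $j$ then comes from a set of size $K2^{O(b+j)}$, so the stage takes $O(K_j(b+j))$ bits. Since $\sum_{b\ge1,j\ge0}(b+j)^{-3}<\infty$, the total is $O(K)+\mathrm{polylog}\,n$.

### 3.2 The load on each stage

Assume $\|y\|_r^r\le V$. Fix the clock and a pipeline. Name each token by its birth update, and give it its own promotion coin for each stage and update.

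A token's *owner* is the item at whose update it entered its current stage. A promotion by any other item is a *theft*. The sequence of entries into stage $j$, with their owners, is determined by eligibility, the birth coins, and the fingerprints and coins of stages below $j$. In particular, it is independent of $h_j$ and of the coins of stages $j,j+1,\dots$.

A birth occurs at a given update with probability $1/s$. For a theft from stage $l$ at an update $x$, three things are necessary:

- $x$ is eligible in one of the last $4^l$ epochs;
- the victim is among the last $2K$ entries into stage $l$;
- the victim's owner collides with $x$ under $h_l$.

So the expected number of thefts from stage $l$ at this update is at most
$$4^l\cdot\frac{2^b}{s}\cdot\frac{2K}{M_l}\le\frac{4^{-(l+1)}}s.$$

A *run* is a birth or a theft, together with the subsequent promotions of that token by the same owner, up to the next theft. We have shown that runs starting in stage $l$ begin at rate at most $4^{-l}/s$ per update.

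Let $W_0,W_1,\dots$ be independent geometric variables on $\{1,2,\dots\}$ with $\mathbb EW_j=2^j$. If a run started in stage $l$ enters stage $j$, it does so $W_l+\dots+W_{j-1}$ occurrences of its owner later. These waiting times are read from the token's coins and are independent of the start of the run.

Sum over the possible starts. The expected number of entries into stage $j$ at an update $t$ of item $x$ is at most
$$\frac1s\sum_{l\le j}4^{-l}\Pr[W_l+\dots+W_{j-1}\le y_x]\ \le\ w_j(t):=\frac{16}s\min(1,y_x2^{-j})^2 .$$
Here we used that, for $l\le j-2$, the probability is at most $\Pr[W_{j-2}\le y_x]\Pr[W_{j-1}\le y_x]\le8y_x^24^{-j}$. Since $1+\gamma\le2$,
$$w_j(t)\le\frac{16}s,\qquad\sum_tw_j(t)\le\frac{16V}s\,2^{-(1+\gamma)j}.\tag{1}$$

The state changes only at entries and clock advances, and the stream has length at most $V$. So (1) gives the bounds on changes and flags in expectation. We halt the filter when either count exceeds 100 times its bound. This proves (a), and lowers the probability in (b) by at most $0.02$. We analyze (b) without halting.

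### 3.3 Proof of (b)

Truncate the stream at the $s$-th occurrence of $i$. By Chernoff bounds, with probability at least $1-2se^{-K/6}\ge0.99$, the first $s$ epochs of the clock have lengths in $[Ks/2,2Ks]$. Fix such a clock. The stream then contains at most $2\eta s$ epoch boundaries.

Let $d_e$ be the number of occurrences of $i$ in epoch $e$. Assign to this epoch, and to these occurrences, the least type $b$ with $d_e\le2^b$. For $a\in[s]$, let $B_a$ be the event that occurrence $a$ gives birth in the pipeline of its own type. Then $\Pr[B_a]=1/s$. By pairwise independence, $Y=\sum_a\mathbf 1_{B_a}$ satisfies
$$\mathbb EY^2\le2+\sum_ed_e^2\,2^{-b(e)}/s\le3.$$

Let $X\le Y$ count those of these tokens that $i$ itself promotes through all stages. We show that $\mathbb EX\ge1/2$. Then $\Pr[X>0]\ge(\mathbb EX)^2/\mathbb EY^2\ge1/12$, and (b) follows because $0.99/12-0.02>1/20$.

Choose $a$ uniformly, condition on $B_a$, and call the resulting token *tagged*. We must show that it fails with probability at most $1/2$.

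Let $W_j$ be its waiting times and put $P_j=W_0+\dots+W_{j-1}$. Its *scheduled stay* $I_{a,j}$ in stage $j$ is the set of updates from occurrence $a+P_j$ up to, but excluding, occurrence $a+P_{j+1}$. For any index $c$ and update $t$,
$$\sum_{a\le c}\Pr[a+P_j>c]\le\mathbb EP_j<2^j,\qquad\sum_a\Pr[t\in I_{a,j}]\le\mathbb EW_j=2^j.\tag{2}$$
There are four ways to fail.

**Running out of occurrences.** By (2), $a+P_J>s$ has probability at most $2^J/s=1/16$.

**Theft.** A thief in stage $j$ must appear within $4^j$ epochs of the birth, be eligible in the birth epoch, and collide with $i$ under $h_j$. The total probability is at most
$$\sum_j4^j\cdot2Ks\cdot\frac{2^b}{s}\cdot\frac1{M_j}\le\frac1{64}.$$

**Expiry.** By (2), the token is scheduled to cross at most $2\eta\cdot2^{j+1}$ epoch boundaries, in expectation, before leaving stage $j$. By Markov's inequality, expiry has probability at most $\sum_j2\eta\,2^{j+1}4^{-j}=8\eta$.

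**Eviction.** Eviction from stage $j$ requires $K_j$ other entries during $I_{a,j}$. Fix $a$ and the tagged token's coins, and let $e$ be its birth epoch. Call a run of another token *exceptional* if its birth epoch is $e$ and its owner is $i$.

By pairwise independence, conditioning on $B_a$ does not change the eligibility probability of any pair other than $(e,i)$. So the bound $w_j(t)$ still holds for entries of non-exceptional runs.

The expected number of exceptional births is at most $d_e2^{-b}\le1$. At most $2K+2$ tokens are born in epoch $e$ in expectation. So the expected number of exceptional thefts is at most $\sum_l(2K+2)/M_l\le1$. Each run enters each stage at most once.

Eviction from stage $j$ therefore has probability at most $(w_j(I_{a,j})+2)/K_j$, where $w_j(E)=\sum_{t\in E}w_j(t)$. The terms $2/K_j$ sum to $O(s^{-\gamma}\log^5s)$.

It remains to average the terms $w_j(I_{a,j})/K_j$. By (2), for any set $E$ of updates,
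$$\frac1s\sum_{a\text{ of type }b}\frac{\mathbb E\,w_j(I_{a,j}\cap E)}{K_j}\le\frac{2^j(b+j)^4}{sK}\,w_j(E).\tag{3}$$
When $E$ is the whole stream, (1) bounds this by
$$16\eta\,(b+j)^42^{-\gamma j}.\tag{4}$$
So type $b_1$ contributes $O(\eta b_1^4)$ in total.

Now let $b$ be a later type, and let $\beta$ be the preceding type, so that $b^4\le2^{\gamma\beta/4}$. By (4), the stages $j\ge\beta/2$ contribute $O(b^42^{-\gamma\beta/2})$.

For the stages $j<\beta/2$, let $E$ be the union of the epochs of type $b$. There are at most $s2^{-\beta}$ such epochs, so $w_j(E)\le32Ks2^{-\beta}$. Count it as a failure if $a$ has type $b$ and occurrence $a+P_{\lceil\beta/2\rceil}$ is not in the same epoch. By (2), this has probability at most $2^{1-\beta/2}$. Otherwise the stays in these stages lie in $E$, and (3) bounds their contribution by
$$\sum_{j<\beta/2}32(b+j)^42^{j-\beta}=O(b^42^{-\beta/2}).$$
So type $b$ contributes $O(2^{-\gamma\beta/4})$, and all later types together contribute $O(2^{-\gamma b_1/4})$.

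The total failure probability is at most
$$\tfrac1{16}+\tfrac1{64}+O(2^{-\gamma b_1/4})+O(\eta b_1^4)+O(s^{-\gamma}\log^5s)\le\tfrac12,$$
by the order in which the constants were chosen. ∎

## 4. The upper bounds for $p>2$

### 4.1 Detectors and counters

Let $\theta=\frac12+\frac1r$, so that $2<\theta r<r$. For a universe size $N\le n$ and powers of two $\sigma,u$, possibly less than 1, put
$$\Delta=\sigma u,\qquad\delta=u\min(\sigma,\sigma^\theta),\qquad Q=N(u/\delta)^r.$$
Note that $Q$ does not depend on $u$.

**Lemma 6.** There is an algorithm $\mathrm{Detector}(N,\sigma,u)$ that always uses $O(N\log(1+\sigma^{-2}))+\mathrm{polylog}\,n$ bits and $O((N/\sigma)\log^*n)$ state changes. Suppose the frequency vector satisfies $\|f\|_r^r\le Nu^r$. Then it flags $O(Q)$ distinct items. Moreover, the number $D_i$ of occurrences of $i$ before its first flag (all of them, if there is no flag) satisfies $\mathbb ED_i^2\lesssim\Delta^2$.

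*Proof.* Put $\rho=\min(1,1/u)$, $s=\rho\Delta$ and $V=N(\rho u)^r$. Then $Vs^{-r}=N\sigma^{-r}\le Q$.

If $s<s_0$, flag every update. There are at most $\min(N,Nu^r)=V\lesssim Q$ distinct items.

Otherwise $\sigma\ge s\ge s_0$. A *thinning* of the stream keeps each update with probability $\rho$. Its expected $r$-th moment is $O(V)$. This is immediate for $u\le1$. For $u>1$ it is $\lesssim\sum_i(\rho f_i+(\rho f_i)^r)\le2N$, by Hölder's inequality.

For each integer $a\ge0$ with $(2^as)^r\le V$, run $C'(a+1)$ copies of $\mathrm{Filter}(2^as,CV)$ on independent thinnings. Here $C$ and $C'$ are large constants.

If $f_i\ge2^{a+1}\Delta$, then $a$ is in this range. With probability at least $1/2$, a thinning has $r$-th moment at most $CV$ and keeps at least $2^as$ of the first $2^{a+1}\Delta$ occurrences of $i$. Lemma 5 then gives $\Pr[D_i\ge2^{a+1}\Delta]\le8^{-a}$, so $\mathbb ED_i^2\lesssim\Delta^2$.

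The costs decay geometrically in $a$. They satisfy the stated bounds because $V/s^2\le N/\sigma^2$, $V/s\le N/\sigma$, and $N\sigma^{-r}\log^*\sigma\lesssim Q$. ∎

We also need a variant of Morris's counter with additive error. A *$\delta$-counter* has gaps $g_c=\lceil\delta(c+1)^{1/r-1}\rceil$ for $c\ge0$. In state $c$ its value is $v(c)=g_0+\dots+g_{c-1}$, and an increment moves it to state $c+1$ with probability $1/g_c$. We have $c\le(v(c)/\delta)^r$. Rounding an integer down to a counter value loses less than $\delta$.

**Lemma 7.** Start a $\delta$-counter in any state. Let $E$ be the supremum, over $x$, of the absolute difference between $x$ and the growth of its value after $x$ increments. Then $\mathbb EE^k\lesssim\delta^k$ for every fixed $k\ge2$.

*Proof.* The holding times $G_c$ are independent and geometric with means $g_c$. The variable $E$ is at most $\delta$ plus the supremum of the absolute partial sums of $G_c-g_c$. Terms with $g_c=1$ vanish. The other terms have $L^k$ norm $O(\delta(c+1)^{1/r-1})$, and these norms are square-summable because $r>2$. Apply the Doob and Marcinkiewicz–Zygmund inequalities. ∎

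### 4.2 Tracking the scale

Since $r<p$, we can afford to track $F_r$ wastefully.

**Lemma 8.** With probability $1-1/n$, one can maintain a 2-approximation of $F_r$ at all times, using $n^{1-2/r}\,\mathrm{polylog}\,n$ bits and $n^{1-1/r}\,\mathrm{polylog}\,n$ state changes.

*Proof.* Let $\zeta=c/\log n$ for a small constant $c$, and take $\sigma\asymp\zeta n^{1/r}$. Apply Lemma 4 to $a_i=f_i^r$.

On the substream of items in $S_\ell$, run $\mathrm{Detector}(n,\sigma,u)$ for every power of two $u\in[n^{-1/r},2m]$. For each detector, give Morris counters to the first $O(Q)\le O(n/\sigma^2)$ distinct flagged items. With $\mathrm{polylog}\,n$ bits and state changes each, all these counters stay between $1-\zeta$ and $1$ times their true counts, with high probability [Mor, NY]. This event can be defined from the counters' own coins, so we condition on it.

Let $\hat f_i$ be the largest count held for $i$, or 0 if there is none. Then $0\le\hat f_i\le f_i$. The least $u$ that satisfies the promise of Lemma 6 gives $\mathbb E(f_i-\hat f_i)^2\lesssim\zeta^2\|f_{S_\ell}\|_r^2$. Since $2r-2\ge r$,
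$$\sum_{i\in S_\ell}\mathbb E(\hat f_i^r-f_i^r)^2\lesssim\zeta^2\|f_{S_\ell}\|_r^{2r}.$$
As $\mathbb E\|f_{S_\ell}\|_r^r=2^{-\ell}F_r$, Lemma 4 gives expected error $O(\zeta\log n)F_r\le F_r/10$. Take the median of $O(\log n)$ copies, and a union bound over all prefixes. ∎

From the running maximum of this estimate we obtain a *schedule* for a universe of size $N$. This is a nondecreasing sequence of powers of two $u_t$ with
$$\|f^{(t)}\|_r\le N^{1/r}u_t\lesssim\|f^{(t)}\|_r ,$$
where $f^{(t)}$ is the frequency vector after $t$ updates. By Hölder's inequality, the final value satisfies $u\lesssim N^{-1/p}\|f\|_p$.

### 4.3 Estimating the moment

**Lemma 9.** Fix a stream over $N$ items and a schedule for it. Let $1/\mathrm{poly}(n)\le\zeta\le1$, and let $\sigma\asymp\zeta N^{1/p}$ be a power of two. One can compute estimates $\hat f_i\ge0$ with
$$\sum_i\mathbb E(\hat f_i^p-f_i^p)^2\lesssim\zeta^2F_p^2 .$$
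Except with probability $O(\log^{-3}n)$, this takes $O(N\log(1+\sigma^{-2}))+\mathrm{polylog}\,n$ bits and $O(((N/\sigma)\log^*n+Q)\log n)+\mathrm{polylog}\,n$ state changes.

*Proof.* A *phase* is a maximal interval on which $u_t$ is constant. There are $O(\log n)$ phases. Let $u_h,\delta_h,\Delta_h$ be the parameters of phase $h$, and let $u,\delta,\Delta$ be the final ones. These parameters at least double from each phase to the next.

Keep a table of tracked items with counter values $v_i$, where $v_i=0$ for untracked items. At the start of phase $h$:

- discard the entries with $v_i<B\delta_h$, for a constant $B\ge1$ fixed below;
- round the other entries down to $\delta_h$-counters;
- replace the detector by a fresh $\mathrm{Detector}(N,\sigma,u_h)$.

An untracked item becomes tracked when it is flagged. Every occurrence of a tracked item increments its counter. At the end, output $\hat f_i=(v_i-\Delta)_+$.

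*Error.* Let $E_{i,h}$ and $D_{i,h}$ be the variables of Lemmas 7 and 6 for phase $h$. Then
$$-\sum_h(E_{i,h}+D_{i,h}+B\delta_h)\le v_i-f_i\le\sum_hE_{i,h}.$$
Minkowski's inequality gives $\mathbb E(\hat f_i-f_i)^2\lesssim\Delta^2$, and $\mathbb E(v_i-f_i)_+^k\lesssim\delta^k$ for each fixed $k$.

For $k\ge2p$ it follows that $\mathbb E(\hat f_i-f_i)_+^{2p}\lesssim\delta^k\Delta^{2p-k}$. Take $k=2p/(1-\theta)$. The bound equals $u^{2p}$ if $\sigma\ge1$, and $\Delta^{2p}$ if $\sigma<1$. In both cases it is at most $\Delta^2u^{2p-2}$.

For $x,y\ge0$ we have $(x^p-y^p)^2\lesssim y^{2p-2}(x-y)^2+(x-y)_+^{2p}$. Therefore
$$\sum_i\mathbb E(\hat f_i^p-f_i^p)^2\lesssim\Delta^2\Big(\sum_if_i^{2p-2}+Nu^{2p-2}\Big)\lesssim\Delta^2\|f\|_p^{2p-2}\lesssim\zeta^2F_p^2 .$$

*Resources.* Let $Z=C_1(Q+\log^4n)$, with $C_1$ so large that each detector flags at most $Z/2$ distinct items. We show by induction that at most $Z$ items are tracked in each phase.

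Suppose this holds in phase $h$. Given the past and the detector, the variables $E_{i,h}$ of tracked items are independent, and the others are zero. By Lemma 7 and Chebyshev's inequality, $\|E_{\cdot,h}\|_r\le C_2Z^{1/r}\delta_h$ except with probability $O(1/Z)$. The constant $C_2$ depends only on $r$.

If this bound has held in every phase so far, then throughout phase $h$,
$$\|v\|_r\le N^{1/r}u_h+2C_2Z^{1/r}\delta_h\le(1+2C_2)Z^{1/r}\delta_h.$$
Take $B=2(1+2C_2)$. Then at most $Z/2$ entries survive into the next phase, which completes the induction.

The same inequality shows that the counter states sum to $O(Z)$. So the table changes $O(Z)$ times per phase. It is described by $N$ nonnegative integers with sum $O(Z)$.

- If $\sigma\ge1$, store it as a multiset. Up to an additive $\mathrm{polylog}\,n$, this takes $O(Q\log2\sigma)=O(N/\sigma^2)$ bits, since $\theta r>2$.
- If $\sigma<1$, store it as an Elias-coded array, in $O(N\log(2/\sigma))+\mathrm{polylog}\,n$ bits. ∎

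**The algorithm for polynomial streams.** Apply Lemma 4 to $a_i=f_i^p$. At level $\ell$, use Lemmas 8 and 9 on the items of $S_\ell$, with
$$N_\ell=n2^{-\ell},\qquad\zeta_\ell=c\varepsilon/(\ell+1)^2.$$
Abort if a resource bound is exceeded. An abort or a failed schedule has probability $o(1)$. In the analysis, ignore aborts and replace the estimates of a level with a failed schedule by exact values. This preserves the hypothesis of Lemma 4.

The expected error is then $\lesssim\sum_\ell2^\ell\zeta_\ell\,\mathbb E\|f_{S_\ell}\|_p^p\lesssim c\varepsilon F_p$. So for small $c$ the algorithm succeeds with probability $0.99$.

Since $\log(1+ax)\le a\log(1+x)$ for $a\ge1$, the space is
$$\lesssim n\log(1+\varepsilon^{-2}n^{-2/p})\sum_\ell(\ell+1)^42^{-\ell(1-2/p)},$$
and the series converges.

For state changes, note that $Q_\ell\le N_\ell/\sigma_\ell+N_\ell/\sigma_\ell^r$. With $\sigma_*=\varepsilon n^{1/p}$,
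$$\sum_\ell N_\ell/\sigma_\ell\lesssim n/\sigma_*,\qquad\sum_\ell N_\ell/\sigma_\ell^r\lesssim n/\sigma_*^r,$$
where the second bound uses $r<p$. For $\sigma_*\ge1$ this gives $O(\varepsilon^{-1}n^{1-1/p}\log n\log^*n)$ changes. The costs of Lemma 8 are of lower order in both measures.

### 4.4 Arbitrary $m$ and $\varepsilon$

We subsample under the control of a Morris counter, as in [BDW]. Let $\Gamma=\lceil(Cn/\varepsilon)^2\rceil$ for a large constant $C$.

An *instance* handles up to $\Gamma^5$ updates with accuracy $\varepsilon/2$. If $\varepsilon\ge1/n$, it is the algorithm above. If $\varepsilon<1/n$, it counts exactly, in $O(n\log\frac1\varepsilon)$ bits, which is within the bound of Theorem 1.

Keep a counter $k$, initially 0, which each update increments with probability $\Gamma^{-k}$. Abort if $k>\log_\Gamma m+3$, so that $k$ takes $O(\log\log m)$ bits. Instance $k$ starts when the counter reaches $k$, and receives each later update with probability $\Gamma^{-k}$. Keep only the last four instances. At the end, output $\Gamma^{pk'}$ times the answer of instance $k'=\max(0,k-3)$.

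Let the true length $m'$ satisfy $\Gamma^{k_0}\le m'<\Gamma^{k_0+1}$. By Markov's inequality, the final $k$ lies in $\{k_0,k_0+1,k_0+2\}$ except with probability $3/\Gamma$. So there are at most three candidates for $k'$.

If $k'=0$, then $m'<\Gamma^4$ and the instance sees the whole stream. Otherwise $\Gamma^{k'+1}\le m'<\Gamma^{k'+4}$. The instance then misses a prefix of expected length at most $2\Gamma^{k'-1}$, and it receives at most $\Gamma^4$ updates in expectation. Its frequency vector $y$ satisfies
$$\mathbb E\|\Gamma^{k'}y-f\|_2\le2\Gamma^{k'-1}+\sqrt{\Gamma^{k'}m'}\le3m'/\sqrt\Gamma\le(3\varepsilon/C)\|f\|_p.$$
Correctness follows from $\|\cdot\|_p\le\|\cdot\|_2$, Markov's inequality, and a union bound over the candidates.

There are $O(1+\log m/\log n)$ instances in all. This proves the upper bounds in Theorems 1 and 3. ∎

## 5. The upper bound for $p<2$

If $1<p<2$, fix $q\in(p,2)$ and put $\psi(x)=\min(x,x^q)$. If $p<1$, put $q=1$ and $\psi(x)=\min(x,1)$. In both cases
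$$\int_0^\infty\psi'(x)x^{-p}\,dx<\infty.\tag{5}$$

### 5.1 Sampling with few distinct items

A *sampler* marks each update independently with probability $\rho$. Each mark causes at most one *emission*, at the same or a later update. An emission reports the item of the update at which it occurs. It is *genuine* if this is the item that was marked.

**Lemma 10.** There are constants $A_*$ and $C$ with the following property. Let $\lambda,K\ge1$ and $A\ge A_*$ be integers bounded by $\mathrm{poly}(n)$. There is a sampler with $\rho=\min(1,A/\lambda)$ that uses $O(K+\log n(\log\log n)^2)$ bits on a universe of size $\mathrm{poly}(n)$. If the frequency vector $z$ satisfies $\sum_x\psi(z_x/\lambda)\le K$, then:

(a) The expected number of distinct emitted items is at most $KA^C$.

(b) The expected number of non-genuine emissions is at most $K/A$.

(c) For each item $i$, the following holds with probability at least $1-1/A$. Every mark among the first $A\lambda$ occurrences of $i$ is emitted genuinely within $\lambda/A$ further occurrences of $i$, provided that many follow.

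*Proof.* If $q=1$, emit every mark immediately. So assume $q>1$.

*Construction.* Put $\gamma=(2-q)/4$. Choose an integer $D$ with $\gamma(1+\gamma)^D\ge4$, and let $C=(1+\gamma)^D+3$. Let $A_g=A^{(1+\gamma)^g}$, and let $G=O(\log\log n)$ be the least $g\ge0$ with $A_g\ge\lambda$. For large $A_*$,
$$\sum_{g\ge h+D}A_g^{-\gamma}\le2A_h^{-4}.\tag{6}$$

We run samplers $G,G-1,\dots,0$ on each update, in this order. Sampler $h$ has parameter $A_h$, and stops after $KA_h^C$ emissions. Sampler 0 is the one we want. Sampler $G$ marks and emits every update.

In sampler $h<G$, a mark creates a token. The token passes through stages $g=G-1,G-2,\dots,h+D$ and is then emitted. If there are no such stages, it is emitted at once.

Stage $g$ has a buffer of capacity $k_g=\lceil KA_g^{-\gamma}\rceil$. It also has its own pairwise independent fingerprint function, whose range size is the least power of two above $KA_g^{C+2}$.

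On entering stage $g$, a token stores the fingerprint of the current item. It moves on at the first later update at which *sampler $g$ emits* an item with that fingerprint. If this is a different item, the token is *stolen*.

*Space.* Stage $g$ takes $O(k_g\log A_g+\log n)$ bits and occurs in at most $g$ samplers. Since $\sum_ggA_g^{-\gamma}\log A_g=O(1)$, the space bound follows. Part (a) holds by the stopping rule.

*Induction.* Let $\mu_h$ be the sum of $z_x$ over the distinct items $x$ emitted by sampler $h$. By downward induction on $h$, we prove (b) and (c) for sampler $h$, together with
$$\mathbb E\mu_h\le2K\lambda A_h^{q-1}.\tag{7}$$
For $h=G$, all three follow from $\|z\|_1\le K\lambda^q$.

Let $h<G$ and $\rho=A_h/\lambda$. Imagine that every update creates a *virtual* token and that nothing is evicted. The trajectories of virtual tokens depend only on the higher samplers and the fingerprints, so they are independent of the marks of sampler $h$. A real token follows its virtual trajectory unless it is evicted.

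*Thefts.* Let $Y$ be the number of virtual tokens that are ever stolen. If a token is first stolen in stage $g$, its item was emitted by sampler $g+1$. That item also collides with another item emitted by sampler $g$, which has probability at most $A_g^{-2}$. Since $A_{g+1}^{q-1}\le A_g$, (6) and (7) give
$$\mathbb EY\le\sum_g\mathbb E\mu_{g+1}\,A_g^{-2}\le4K\lambda A_h^{-4}.$$
Multiplying by $\rho$ proves (b).

The items that are marked or have $z_x\ge\lambda$ have expected total frequency at most
$$\sum_xz_x\min(1,\rho z_x)\le K\lambda A_h^{q-1}.$$
Every other emitted item has frequency below $\lambda$ and requires a non-genuine emission. Together with (b), this proves (7).

*Loads.* At most $N_g:=\mu_{g+1}+Y$ virtual tokens enter stage $g$, and $\mathbb EN_g\le3K\lambda A_g^{q-1+\gamma}$. At most $\mu_{\min(h+D,G)}+Y$ virtual tokens finish. So the expected number of emissions is at most $3KA_hA_{h+D}=3KA_h^{C-2}$, and the stopping rule applies with probability at most $3A_h^{-2}$.

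*Proof of (c).* Fix $i$. For each stage $g$, cut the first $A_g\lambda$ occurrences of $i$ into blocks of $\lceil\lambda A_g^{\gamma-1}\rceil$. Require that:

- (c) holds for $i$ in sampler $g$;
- every complete block contains a mark of sampler $g$;
- no other item emitted by sampler $g$ has the stage-$g$ fingerprint of $i$.

Some requirement fails with probability at most $\sum_g(A_g^{-1}+A_g^2e^{-A_g^\gamma}+A_g^{-2})=O(A_h^{-4})$.

Suppose they all hold. Consider the virtual tokens created by the first $A_h\lambda$ occurrences of $i$. None is stolen. Each waits in stage $g$ for at most two blocks plus the delay of sampler $g$, hence for at most $d_g=5\lambda A_g^{\gamma-1}$ occurrences of $i$. By (6), the total delay is at most $\lambda/A_h$.

The $d_g$ decrease rapidly with $g$, and each is at least 5. So at most $2d_g$ of these tokens are in stage $g$ at any given update. There are therefore at most $2d_gN_g$ pairs consisting of one of these tokens and another token that enters stage $g$ during its stay.

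Both tokens of a pair are real with probability $\rho^2$. An eviction requires $k_g$ real pairs. Thus the probability that the requirements hold and one of these tokens is evicted is at most
$$\sum_g\frac{2\rho^2d_g\,\mathbb EN_g}{k_g}\le30A_h^2\sum_gA_g^{q-2+3\gamma}=30A_h^2\sum_gA_g^{-\gamma}\le60A_h^{-2}.$$
The total failure probability is $O(A_h^{-2})\le1/A_h$. ∎

### 5.2 Proof of Theorem 2

If $\varepsilon<1/n$, exact counting takes $O(n\log n)=O(\varepsilon^{-2})$ bits. So assume $\varepsilon\ge1/n$. Let $R\asymp\varepsilon^{-2}$ be a sufficiently large power of two, and let $P=nR$.

Błasiok, Ding and Nelson [BDN] show that $O(\log n\log\log n)$ bits suffice to maintain a 2-approximation of $\|f^{(t)}\|_p$ at all times, with probability $0.99$. This gives nondecreasing powers of two $T_t$ with
$$P\|f^{(t)}\|_p\le T_t\le8P\|f^{(t)}\|_p.$$
Condition on such a sequence, and let $T$ be its final value.

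**An ideal estimator.** For each *copy* $c\in[R]$ and each $i\in[n]$, let $\xi_{c,i}$ be uniform on $\{1/P,2/P,\dots,1\}$. These variables are 4-wise independent. Replace each update $i$ by $\lfloor P\xi_{c,i}^{-1/p}\rfloor$ occurrences of the item $(c,i)$, for every $c$. Let $z_{c,i}$ be the resulting frequencies. For all $x>0$,
$$\mathbb E\,\#\{i:z_{c,i}\ge x\}\le(P\|f\|_p/x)^p\le(T/x)^p.\tag{8}$$

Put $\phi(x)=\min(1,(x-1)_+)$ and $a_c=\sum_i\phi(z_{c,i}/T)$. Integrating the tail, and allowing an error of $2/P$ per item for rounding, gives
$$\mathbb Ea_c=\kappa\,(P/T)^pF_p\pm2/R,\qquad\kappa=\int_1^2x^{-p}dx.$$
Also $\operatorname{Var}(\sum_ca_c)\le R$ and $(P/T)^pF_p\ge8^{-p}$. It therefore suffices to estimate $\sum_ca_c$ with expected error $O(\sqrt R)$.

Apply Lemma 4 to the copies, and write $R_\ell=|S_\ell|=R2^{-\ell}$. We will construct estimates with
$$\mathbb E\sum_{c\in S_\ell}(\hat a_{\ell,c}-a_c)^2\lesssim R_\ell\,2^{-2\ell/q}.\tag{9}$$
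The expected error is then $\lesssim\sqrt R\sum_\ell2^{\ell/2-\ell/q}=O(\sqrt R)$, because $q<2$.

**Level $\ell$.** Let $\alpha=6+\lceil4/p\rceil$. For each power of two $T'$, run an instance that assumes $T=T'$, during the times when $2^{-\alpha(\ell+1)}T'\le T_t\le T'$. Only $O(\ell+1)$ instances are alive at once. We use and analyze only the one with $T'=T$. Put
$$\lambda=\lceil2^{-\ell/q}T\rceil,\qquad K=\lceil C_1(\ell+1)^2R_\ell\,2^{\ell p/q}\rceil.$$

The instance processes the items $(c,i)$ with $c\in S_\ell$. It runs independent samplers from Lemma 10, all with these values of $\lambda$ and $K$:

- $4\ell+1$ *coarse* samplers, with parameter $A_*$;
- one *fine* sampler, with parameter $A=A_*2^{\alpha\ell}$ and marking rate $\rho$.

The *key* of $(c,i)$ is $(c,\pi(i))$, where $\pi$ is a pairwise independent hash to $C_2(\ell+1)$ bits. A coarse emission inserts its key into a table, unless the key is already there. The table has capacity $C_3(\ell+1)^3K$. A fine emission adds $1/\rho$ to the value of its key, if the key is present and the value is below $2T$. Finally,
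$$\hat a_{\ell,c}=\min\Big(2^\ell,\ \sum_{\text{keys of copy }c}\phi(\text{value}/T)\Big).$$

By (5) and (8), $\mathbb E\sum\psi(z_{c,i}/\lambda)\lesssim R_\ell2^{\ell p/q}$, where the sum is over the items of this level. Take $C_1$ and $C_3$ large. By Markov's inequality and Lemma 10(a), with probability $0.99$ the promise of Lemma 10 holds at every level and no table that we use overflows. In the analysis, replace the estimates of any level where this fails by exact values.

**Accuracy.** Call an item *large* if $z_{c,i}\ge T/8$, and let $n_c$ be the number of large items in copy $c$. By (8) and 4-wise independence, $\mathbb En_c^4=O(1)$.

Call a copy *bad* if one of the following five events happens in it. Each event affects $O(R_\ell2^{-4\ell})$ copies in expectation.

1. *Some item has frequency above $2^{4\ell/p}T$, or has more than $\lambda$ occurrences before the instance starts.* Apply (8) to the whole stream and to the missed prefix.

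2. *Some item that is not large gets more than $\rho T$ fine marks.* This is impossible if $\rho=1$. Otherwise $\rho T\ge A$, and for an item of frequency $z$ the probability is at most $(ez/T)^{\rho T}\le2^{-A}(8z/T)^2$. By (8), the expected sum of $(z/T)^2$ over such items in one copy is $O(1)$.

3. *Some large item of frequency $z\le2^{4\ell/p}T$ is mishandled.* Such an item has $z\le2^{-4\ell}A\lambda$. There are three ways to mishandle it, each of probability at most $2^{-4\ell}$:
   - Lemma 10(c) fails for it in the fine sampler.
   - The instance sees $2\lambda$ of its occurrences without a coarse emission. Each coarse sampler prevents this with probability at least $1/2$.
   - At some time, its number of fine marks divided by $\rho$ differs by more than $\lambda$ from its number of occurrences seen. Kolmogorov's inequality bounds the probability by $z/(A\lambda)$.

4. *A non-genuine fine emission reports an item of the copy.* By Lemma 10(b), at most $K/A$ copies are affected in expectation.

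5. *Two distinct items emitted by the fine sampler share a key.* By Lemma 10(a), the expected number of such emitted items is $R_\ell2^{O(\ell+1)}$. So in expectation, all but $R_\ell2^{-4\ell}$ copies contain only $2^{O(\ell+1)}$ of them. In each of those copies a collision has probability at most $2^{-4\ell}$, if $C_2$ is large.

In a copy that is not bad, every positive value belongs to a single item. Items that are not large contribute zero to both the estimate and $a_c$. Every large item has value $z_{c,i}\pm O(\lambda)$, apart from the cap near $2T$, which does not affect $\phi$. Hence
$$|\hat a_{\ell,c}-a_c|\lesssim n_c2^{-\ell/q}+(n_c-2^\ell)_+\le n_c2^{-\ell/q}+n_c^22^{-\ell}.$$

In a bad copy, $(\hat a_{\ell,c}-a_c)^2\le4^\ell+n_c^2$. By Cauchy–Schwarz, the bad copies contribute $O(R_\ell4^{-\ell})$ in expectation. Since $q\ge1$, this proves (9).

**Space.** There are $R_\ell2^{O(\ell+1)}$ possible keys, and $K\ge R_\ell$. Each value has $2^{O(\ell+1)}$ possibilities. So a table costs $O(\ell+1)$ bits per unit of capacity. The total space is
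$$\lesssim\sum_{\ell\le\log R}\Big((\ell+1)^7R\,2^{-\ell(1-p/q)}+(\ell+1)^2\log n(\log\log n)^2\Big)\lesssim R+\log^3\!R\,\log n(\log\log n)^2.$$
If $R\le\log^2n$, the last term is $O(\log n(\log\log n)^5)$. Otherwise it is $O(R)$. ∎

## 6. Lower bounds for $p>2$

### 6.1 Space

Woodruff and Zhou [WZ, Theorem 1.3] prove that $\Omega(\varepsilon^{-2}n^{1-2/p})$ bits are needed when $\varepsilon\ge Cn^{-1/p}$, using streams of length $O(n)$. For constant $\varepsilon$ this is due to [CKS]. By monotonicity in $\varepsilon$, $\Omega(n)$ bits are needed for all smaller $\varepsilon$.

It remains to treat the case $M:=\lfloor2^{-p-3}/(\varepsilon n^{1/p})\rfloor\ge2$. Alice streams a uniformly random vector $x\in\{0,\dots,M-1\}^n$. She sends Bob the memory state and $\lfloor\|x\|_p^p\rfloor$. To learn $x_j$, Bob appends $H=\lceil Mn^{1/p}\rceil$ copies of $j$.

The resulting moment is $\|x\|_p^p+(H+x_j)^p-x_j^p\le2^{p+1}H^p$. So with probability $2/3$, Bob learns $(H+x_j)^p-x_j^p$ to within $\varepsilon2^{p+1}H^p+1\le H^{p-1}$. The possible values of this quantity are at least $pH^{p-1}$ apart, so he recovers $x_j$.

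By Fano's inequality and the independence of the coordinates, the message has $\Omega(n\log M)$ bits. Only $O(\log(nM))$ of them lie outside the memory state.

Finally, streams consisting of a single item give $\Omega(\log m)$ disjoint ranges of correct outputs. A final state can answer at most one of these ranges with probability $2/3$. So $\Omega(\log\log m)$ bits are needed. This completes Theorem 1. ∎

### 6.2 State changes

We refine the planted-block argument of [JWZ]. The algorithm may have unlimited memory, a random initial state, and free access to the current time.

The hard stream has *rounds* $u=1,2,4,\dots$, up to $m/(4n)$. Round $u$ consists of $n$ *bursts*, each repeating an independent uniform item $u$ times. Group the bursts of each round into blocks of $w=\lceil C\varepsilon n^{1/p}\rceil$, for a large constant $C$. There are $\Omega(\varepsilon^{-1}n^{1-1/p}\log m)$ complete blocks. It suffices to show that each block contains a state change with probability $\beta=\Omega(1)$.

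Fix a block in round $u$, and let $f$ be the frequency vector of the prefix before it. Let $j$ be a fresh uniform item, and let $H=\lceil un^{1/p}\rceil$. Consider two streams of equal length, at most $m$:

- Stream 0 is the prefix, then the block, then $H$ copies of $j$.
- Stream 1 is the prefix, then $wu+H$ copies of $j$.

*The moments differ.* Each coordinate up to the end of the block has $L^p$ norm $O(u)$, by Minkowski's inequality over the rounds. So $\Phi=\|f+He_j\|_p^p$ has expectation $O(H^p)$, and each burst of the block adds $O(u^p)$ to the moment in expectation.

With probability at least $0.9$, the block avoids $j$ and the two final moments satisfy
$$F^{(0)}\le\Phi+O(wu^p)\lesssim H^p,\qquad F^{(1)}\ge\Phi+wuH^{p-1}.$$
For large $C$ and $n$ this gives $F^{(1)}>(1+4\varepsilon)F^{(0)}$. No output is then correct for both streams.

*The states rarely differ.* Condition on the state $S$ after the prefix. Let $\alpha_k$ be the probability that the $k$-th burst of the block, with a uniform item and started in state $S$, changes the state.

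In stream 0, the block causes a change with probability
$$1-\prod_k(1-\alpha_k)\ge\tfrac12\min\Big(1,\sum_k\alpha_k\Big).$$
In stream 1, the corresponding $wu$ updates cause a change with probability at most $\min(1,\sum_k\alpha_k)$, by a union bound over the burst containing the first change. Averaged over $S$, this is at most $2\beta$.

Couple the two executions by using the same coins on the prefix and on the last $H$ updates. Their outputs then agree with probability at least $1-3\beta$. Both outputs are correct with probability at least $1/3$. Hence $3\beta\ge1/3-0.1$, which completes Theorem 3. ∎

## References

- [AKO] A. Andoni, R. Krauthgamer, K. Onak. Streaming algorithms via precision sampling. FOCS 2011.
- [AMS] N. Alon, Y. Matias, M. Szegedy. The space complexity of approximating the frequency moments. JCSS 58, 1999.
- [BDN] J. Błasiok, J. Ding, J. Nelson. Continuous monitoring of $\ell_p$ norms in data streams. APPROX-RANDOM 2017.
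- [BDW] A. Bhattacharyya, P. Dey, D. Woodruff. An optimal algorithm for $\ell_1$-heavy hitters in insertion streams and related problems. PODS 2016.
- [BKSV] V. Braverman, J. Katzman, C. Seidell, G. Vorsanger. An optimal algorithm for large frequency moments using $O(n^{1-2/k})$ bits. APPROX-RANDOM 2014.
- [BO] V. Braverman, R. Ostrovsky. Generalizing the layering method of Indyk and Woodruff: recursive sketches for frequency-based vectors on streams. APPROX-RANDOM 2013.
- [BZ] M. Braverman, O. Zamir. Optimality of frequency moment estimation. STOC 2025. Erratum in arXiv:2411.02148.
- [CKS] A. Chakrabarti, S. Khot, X. Sun. Near-optimal lower bounds on the multi-party communication complexity of set disjointness. CCC 2003.
- [EV] C. Estan, G. Varghese. New directions in traffic measurement and accounting. SIGCOMM 2002.
- [Gan] S. Ganguly. Taylor polynomial estimator for estimating frequency moments. ICALP 2015.
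- [IW] P. Indyk, D. Woodruff. Optimal approximations of the frequency moments of data streams. STOC 2005.
- [JW] R. Jayaram, D. Woodruff. Towards optimal moment estimation in streaming and distributed models. APPROX-RANDOM 2019.
- [JWZ] R. Jayaram, D. Woodruff, S. Zhou. Streaming algorithms with few state changes. PODS 2024. arXiv:2406.06821.
- [KNW1] D. Kane, J. Nelson, D. Woodruff. An optimal algorithm for the distinct elements problem. PODS 2010.
- [KNW2] D. Kane, J. Nelson, D. Woodruff. On the exact space complexity of sketching and streaming small norms. SODA 2010.
- [LW] Y. Li, D. Woodruff. A tight lower bound for high frequency moment estimation with small error. APPROX-RANDOM 2013.
- [Mor] R. Morris. Counting large numbers of events in small registers. CACM 21, 1978.
- [NY] J. Nelson, H. Yu. Optimal bounds for approximate counting. PODS 2022.
- [Woo] D. Woodruff. Optimal space lower bounds for all frequency moments. SODA 2004.
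- [WXZ] D. Woodruff, S. Xie, S. Zhou. Tight bounds for distributed norm estimation. arXiv:2612.02270, 2026.
- [WZ] D. Woodruff, S. Zhou. Separations for estimating large frequency moments on data streams. ICALP 2021. arXiv:2105.03773.
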